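\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}\newcommand{\bk}{\Bbbk}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\IW}{\mathcal{IW}}
\newcommand{\scO}{\mathscr O}\newcommand{\scK}{\mathscr K}\newcommand{\bX}{\mathbf X^\vee}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\bU}{\mathbf U}\newcommand{\bN}{\mathbf N}
\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}\newcommand{\bm}{\mathbf m}
\newcommand{\sS}{\mathsf S}\newcommand{\sT}{\mathsf T}\newcommand{\sO}{\mathsf O}\newcommand{\sD}{\mathsf D}
\newcommand{\Wf}{W_{\mathrm f}}\newcommand{\Rep}{\mathrm{Rep}}\newcommand{\Weyl}{\mathrm{Weyl}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\re}{Re}
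\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{An Iwahori--Whittaker model for parabolic quantum categories O}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that twisted Iwahori--Whittaker sheaves on any partial affine flag variety lying over the affine Grassmannian are described by a parabolic category O for the mixed quantum group of the Langlands dual group. The equivalence holds over the integers, with the quantum parameter and the monodromies as independent variables. It therefore holds at every root of unity, for every monodromy and in every characteristic. The case of untwisted sheaves on the affine Grassmannian is the Iwahori--Whittaker model of Bezrukavnikov--Gaitsgory--Mirkovi\'c--Riche--Rider.
\end{abstract}

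\maketitle

\section{Introduction}

\subsection{Deforming the Iwahori--Whittaker model}

Let $G$ be a connected reductive group with affine Grassmannian $\Gr$. The main theorem of~\cite{bgmrr} identifies the Satake category of $G$ with the category of Iwahori--Whittaker perverse sheaves on $\Gr$. Combined with the geometric Satake equivalence, it gives a t-exact equivalence
\begin{equation}\label{eq:intro}
\Db_{\IW}(\Gr,\bk)\cong\Db\Rep(G^\vee_\bk).
\end{equation}
It was proved for \'etale sheaves. It has since been extended, with integral coefficients, to the classical topology~\cite{sandvik} and to motives~\cite{chs}.

The left-hand side of~\eqref{eq:intro} can be varied in three ways. One can replace $\Gr$ by the partial affine flag variety $\Fl_J$ attached to a subset $J$ of the set $\sS$ of simple roots; here $\Fl_\sS=\Gr$, and $\Fl_\varnothing=\Fl$ is the affine flag variety. One can twist sheaves along the determinant line bundle, with monodromy $v^2$. And one can twist them along the remaining line bundles, with monodromies $t_i^2$ for $i\notin J$.

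We do all three at once. Our main result, Theorem~\ref{thm:main}, is an equivalence
\begin{equation}\label{eq:intro2}
\Db_{\IW}(\Fl_J,\bk)\cong\sD_J(\bk)
\end{equation}
for every $J$, every commutative Noetherian ring $\bk$ of finite global dimension, and all values of the twisting parameters in $\bk^\times$. The right-hand side is the derived category generated by the parabolic Verma modules of a quantum group with parameter $v$, whose weights are shifted by the $t_i$. This quantum group has divided powers along the parabolic subalgebra, and the dual integral form along the opposite nilradical. For $J=\sS$ it is Lusztig's quantum group, and setting $v=1$ gives~\eqref{eq:intro}.

\subsection{Relation with conjectures of Lurie and Gaitsgory}

For coefficients of characteristic $0$, the case $J=\sS$ of~\eqref{eq:intro2} was conjectured by Lurie, and proved by Gaitsgory~\cite{g1} when $v$ is not a root of unity. Gaitsgory~\cite{g2} introduced the mixed quantum group that occurs for $J=\varnothing$.

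The result closest to ours is due to Yang~\cite{yang}. It is the case $J=\varnothing$, $t_i=1$, for a coefficient field of characteristic $0$ and a parameter avoiding small torsion. Campbell--Dhillon--Raskin~\cite{cdr} describe twisted Whittaker $\mathcal D$-modules, also in parahoric cases, by Kac--Moody representations, at levels that are irrational or have denominator prime to the bad primes. Theorem~\ref{thm:main} has none of these restrictions on the coefficients and the parameters.

\subsection{Relation with results of Arkhipov--Bezrukavnikov}

For $v=1$ and $J=\varnothing$, our modules are equivariant sheaves on a fiber of the multiplicative Grothendieck--Springer resolution. Thus~\eqref{eq:intro2} also quantizes the equivalence of~\cite{ab}. That equivalence has parabolic~\cite{cd} and universally monodromic~\cite{dt} versions in characteristic $0$, and a version in characteristic larger than explicit bounds~\cite{br}. A key step in its proof is extended to general coefficients in~\cite{taylor}. These works concern $v=1$, where central sheaves are available. We use neither central sheaves nor the Satake equivalence.

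\subsection{Relation with factorizable sheaves}

As in~\cite{g1,yang}, we push sheaves forward from zastava spaces to spaces of divisors. Extracting quantum groups from the topology of the latter goes back to~\cite{sv,bfs}; see also~\cite{kapranov} and, for divided powers, \cite{bm}. Working over the universal base, where the category is generically semisimple, is an idea we take from~\cite{dt}.

The main difficulty is to identify the integral form that the geometry produces. In characteristic $0$ and away from small torsion this is the subject of~\cite{g3}. Our new argument is Proposition~\ref{prop:integral}: a defect in the integral form would give a morphism between standard perverse sheaves that is incompatible with their having simple socles.

\subsection{Applications and scope}

In Section~\ref{sec:app} we obtain the abelian equivalence for $\Gr$, and some structural properties of quantum categories O. We work throughout in the classical topology. We do not treat factorization structures, and for $J=\sS$, $v=1$ we do not compare our functor with the convolution functor of~\cite{bgmrr}.

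\section{Twisted sheaves on partial affine flag varieties}

\subsection{Notation}

Let $G$ be a complex connected reductive group which is not a torus. Fix opposite Borel subgroups $B^\pm=TU^\pm$. Let $\bX=X_*(T)$, let $\Wf$ be the Weyl group, and let $W=\Wf\ltimes\bX$. The simple roots of $U^+$ are $\alpha_i$ ($i\in\sS$), and $2\rho$ is the sum of the positive roots. A pinning gives maps $\varphi_i:\mathrm{SL}_2\to G$, root subgroups $x_i:\C\to U^+$, and characters $\chi_i:U^+\to\C$; put $\chi=\sum\chi_i$. As in~\cite{bgmrr}, we assume given $\varsigma\in\bX$ with $\langle\varsigma,\alpha_i\rangle=1$ for all $i$.

For $J\subset\sS$ let $Q_J=\sum_{j\in J}\Z_{\ge0}\alpha_j^\vee$, and let $Q=Q_\sS$. We write $|\beta|$ for the height of $\beta\in Q$, and $\mu\preceq\lambda$ if $\lambda-\mu\in Q$. Put
\[
\Lambda_J=\{\lambda\in\bX:\langle\lambda,\alpha_j\rangle\ge1\text{ for all }j\in J\}.
\]
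Fix an even, positive definite, $\Wf$-invariant form $(-,-)$ on $\bX$, and put $d_i=(\alpha_i^\vee,\alpha_i^\vee)/2$. Then $(\lambda,\alpha_i^\vee)=d_i\langle\lambda,\alpha_i\rangle$.

Let $\scK=\C(\!(z)\!)$ and $\scO=\C[\![z]\!]$. Let $P_J\subset G_\scO$ be the preimage of the parabolic subgroup containing $B^-$ with Levi factor $L_J$. Put $\Fl_J=G_\scK/P_J$, with projection $\pi_J:\Fl\to\Fl_J$. We omit $J$ from the notation when it is empty.

The form determines a central extension $\widehat G$ of $G_\scK$ by $\Gm$, split over $G_\scO$, in which $T$ acts on the fiber over $z^\lambda$ through the character $(\lambda,-)$; see~\cite{bd}. It gives a torsor over $\Fl_J$ for the torus $\widehat T_J=\Gm\times L_J/[L_J,L_J]$. Let $R_J$ be the group ring of $X_*(\widehat T_J)$, with basis $(e^\kappa)$, and let $K_J$ be its fraction field. Put
\[
v=e^{(1,0)},\qquad v_i=v^{d_i},\qquad t_i=e^{(0,\alpha_i^\vee)},\qquad \cA=\Z[v^{\pm1}].
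\]
Thus $t_j=1$ in $R_J$ for $j\in J$. A \emph{coefficient ring} $\bk$ is a commutative Noetherian $R_J$-algebra of finite global dimension.

Let $\cL$ be the following rank-one $\bk$-local system on $\widehat T_J$. Its fiber at $h$ is generated by symbols $[\ell]$, for $\ell$ in the Lie algebra with $\exp(2\ell)=h^2$, subject to
\[
[\ell+\pi\sqrt{-1}\,\kappa]=e^\kappa[\ell].
\]
We call $\ell$ a \emph{determination}. Since $\cL$ descends to the quotient of $\widehat T_J$ by its $2$-torsion, we divide by this subgroup everywhere, and so ignore signs. We can then choose lifts $\hat z^\lambda\in\widehat G$ that are multiplicative in $\lambda$.

\subsection{Iwahori--Whittaker categories}

A \emph{twisted sheaf} on $\Fl_J$ is a sheaf on the above torsor that transforms by $\cL$ under $\widehat T_J$. Its pullback along any map to the torsor is an ordinary sheaf. All derived categories carry their dg enhancements.

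Let $I^+\subset G_\scO$ be the Iwahori subgroup for $B^+$. Let $\chi_0$ be the character $a\mapsto\chi(a(0))$ of its pro-unipotent radical, and let $I_0=\ker\chi_0$. Consider the $(I_0\rtimes\varsigma(\Gm))$-equivariant constructible derived category of twisted sheaves. We define $\Db_\IW(\Fl_J,\bk)$ as its quotient by the complexes whose cohomology is locally constant along $I^+$-orbits. This is the Kirillov model, which replaces the Artin--Schreier sheaf in the classical topology~\cite{gl,sandvik}.

The recollement functors for unions of $I^+$-orbits descend to the quotient. Call the orbit $X_y^J=I^+yP_J/P_J$ \emph{relevant} if no $x_i(\C)$ fixes its base point. On any other orbit $I_0$ is transitive, and the quotient category is zero.

On a relevant orbit, $\chi_0$ induces a function whose fibers are the $I_0$-orbits, so we are dealing with twisted $\Gm$-equivariant complexes on $\C$. Modulo a constant complex, each of these is extended by zero from $\C^\times$, and such extensions are right orthogonal to the constant complexes. Hence the quotient is $\Db(\bk\text{-mod})$. The equivalence is the vanishing cycles functor, that is, $R\Gamma_c$ of a closed half-plane with $0$ on its boundary.

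Gluing gives the perverse t-structure. Each relevant orbit has a standard and a costandard perverse sheaf, $\Delta_y^J$ and $\nabla_y^J$. The orbit $X_\lambda^J$ of $z^\lambda$ is relevant if and only if $\lambda$ is dominant and lies in $\Lambda_J$. The orbit $X_y\subset\Fl$ is relevant if and only if $y$ is minimal in $\Wf y$, with lengths defined by $P_\varnothing$. We write $\pi_J^\dagger$ for the t-exact shift of $\pi_J^*$.

\subsection{Convolution}

For $y\in W$, let $\sT_y$ be right convolution on $\Fl$ with the standard perverse sheaf of $P_\varnothing yP_\varnothing/P_\varnothing$. It changes the homomorphism $R\to\bk$ by $y$; we leave this implicit. We use the following standard rank-one facts; see~\cite[\S2]{bbm} and~\cite[\S3]{ly}.

The functor $\sT_y$ is a left t-exact equivalence, and $\sT_{y'}\sT_y\cong\sT_{yy'}$ when lengths add. If $s$ is a simple reflection and $y<ys$ are both relevant, then $\sT_s\Delta_y\cong\Delta_{ys}$. Over a field there are two cases.
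\begin{itemize}
\item If the monodromy along the coroot of $s$ is nontrivial, then $\sT_s$ is t-exact, and it preserves standard objects and costandard objects.
\item Otherwise the twisting descends along the $\mathbb P^1$-bundle $\pi_s$ attached to $s$. Then $\sT_s\pi_s^\dagger\cong\pi_s^\dagger[-1]$, and there is a triangle $\cF\to\sT_s\cF\to\pi_s^\dagger\pi_{s!}\cF$.
\end{itemize}

The next lemma is a twisted version of~\cite[\S2.1]{bbm}.

\begin{lem}\label{lem:socle}
If $\bk$ is a field, each $\Delta_y$ has a simple socle, and every nonzero morphism between standard objects on $\Fl$ is injective.
\end{lem}

\begin{proof}
Call an object \emph{clean} if it is both standard and costandard. We show by induction on length that the socle of $\Delta_y$ is simple and clean, and that the quotient by it has no clean composition factor. This is clear in length $0$.

Let $y<ys$ be relevant. In the first case above, apply $\sT_s$. In the second, $\Delta_y\subset\Delta_{ys}$, and the composition factors of the quotient have the form $\pi_s^\dagger L$. These are nonzero on two relevant orbits, so they are not clean. Moreover
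\[
\Hom(\pi_s^\dagger L,\Delta_{ys})=\Hom(\pi_s^\dagger L[1],\Delta_y)=0.
\]
This completes the induction.

The image of a nonzero morphism between standard objects has a clean subobject. So the kernel cannot contain the socle of the source, and is zero.
\end{proof}

For $\nu$ dominant, the stalk of $\sT_\nu\cF$ at $\hat g$ is, up to the shift $[\langle\nu,2\rho\rangle]$, the compactly supported cohomology of $\cF$ over
\begin{equation}\label{eq:Tnu}
\{\hat g\,n\,\hat z^{-\nu}:n\in U^-[z]/z^{-\nu}U^-[z]z^\nu\}.
\end{equation}
If $\nu$ is orthogonal to the roots in $J$, the same formula defines a functor $\sT_\nu$ on $\Fl_J$. The correspondence on $\Fl$ is the pullback of the one on $\Fl_J$ along either projection. So $\sT_\nu$ and its right adjoint commute with the conservative functor $\pi_J^\dagger$, and $\sT_\nu$ is again an equivalence. It sends $\Delta^J_\lambda$ to $\Delta^J_{\lambda+\nu}$.

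Following~\cite{ab}, for $\lambda\in\Lambda_J$ we define the \emph{Wakimoto object}
\[
\cW_\lambda^J=\sT_\nu^{-1}\Delta^J_{\lambda+\nu},
\]
for any such $\nu$ with $\lambda+\nu$ dominant. It lies in perverse degrees $\le0$. For dominant $\lambda\in\Lambda_J$, the fibers of $X_\lambda\to X_\lambda^J$ are open cells in the fibers of $\pi_J$. By adjunction, for all $\lambda\in\Lambda_J$ we obtain
\begin{equation}\label{eq:adj}
R\Hom(\cW_\lambda^J,\cF)\cong R\Hom(\cW_\lambda,\pi_J^\dagger\cF).
\end{equation}

\begin{lem}\label{lem:gen}
The objects $\cW^J_\lambda$ generate $\Db_\IW(\Fl_J,\bk)$ as a thick subcategory.
\end{lem}

\begin{proof}
Let $\cF$ be supported on a closed finite union $X$ of orbits. Let $\nu$ be a large multiple of a dominant coweight whose stabilizer is the Weyl group of $L_J$. Suppose that $\sT_\nu\cF$ is nonzero on the relevant orbit of $z^\lambda w$, with $w\in\Wf$. Relevance implies that $\lambda$ is dominant.

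The set~\eqref{eq:Tnu} for this point meets $X$, and a cocharacter of $T$ contracts it to $z^{\lambda-w\nu}w$. So $\lambda-w\nu$ lies in a finite set independent of $\nu$. For $\nu$ large, this forces $w\nu$ to be dominant, so that $w\in L_J$. Hence $\sT_\nu\cF$ lies in the thick subcategory generated by the $\Delta_\lambda^J$.
\end{proof}

\section{Quantum groups vs.\ Iwahori--Whittaker}

\subsection{Parabolic categories O}

We label the weight $\lambda-\varsigma$ by $\lambda$, and put $K_i(\lambda)=t_iv_i^{\langle\lambda,\alpha_i\rangle-1}$. Consider the $K_J$-algebra with orthogonal idempotents $1_\lambda$ ($\lambda\in\bX$) and generators $E_i,f_i$ of weights $\pm\alpha_i^\vee$, subject to the quantum Serre relations and
\[
[E_i,f_j]1_\lambda=\delta_{ij}\bigl(K_i(\lambda)-K_i(\lambda)^{-1}\bigr)1_\lambda .
\]
Put $F_i=f_i/(v_i-v_i^{-1})$. Let $\bU^+$ be the $\cA$-algebra generated by all divided powers $E_i^{(n)}$, and let $\bU_J^-$ be the one generated by the $F_j^{(n)}$ with $j\in J$.

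For sequences $\bi,\bj$ in $\sS$, put $E_\bi=E_{i_1}\cdots E_{i_n}$ and $f_\bj=f_{j_n}\cdots f_{j_1}$. On a highest weight vector $\eta$ of weight $\lambda$, the relations give
\begin{equation}\label{eq:shap}
E_\bi f_\bj\eta=\sum_\tau\prod_{l=1}^n(\kappa_l-\kappa_l^{-1})\,\eta,\qquad
\kappa_l=K_{j_l}\Bigl(\lambda-\sum_{k<l,\ \tau(k)<\tau(l)}\alpha_{j_k}^\vee\Bigr).
\end{equation}
Here $\tau$ runs over the permutations with $i_{\tau(k)}=j_k$ for all $k$. The leading term
\[
\langle E_\bi,f_\bj\rangle=\sum_\tau\prod_l\kappa_l/K_{j_l}(\lambda)
\]
is a normalization of the nondegenerate pairing of~\cite[\S1.2]{lusztig}.

Let $\bN\subset\mathbb Q(v)\otimes\bU^-_\sS$ be the lattice dual to $\bU^+$. It is a subalgebra, and the ordered monomials in the rescaled root vectors $(v_\beta-v_\beta^{-1})F_\beta$ form a basis of it~\cite[\S\S38.2, 41.1]{lusztig}. Any product $\prod_if_i^{n_i}$ over distinct indices pairs to a unit with $\prod_iE_i^{(n_i)}$.

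\begin{lem}\label{lem:alg}
We have $\bU_J^-\bN\subset\bN\bU_J^-$. The $R_J$-span $\dot\bU_J$ of the sets $\bN\bU_J^-1_\lambda\bU^+$ is a subalgebra. It is free as a right module over the span $\dot\bU_J^{\ge}$ of the sets $\bU_J^-1_\lambda\bU^+$.
\end{lem}

\begin{proof}
Identify $\bN=(\bU^+)^*$ with the dual Verma module of trivial highest weight for Lusztig's integral form. Evaluation on the $E_\bi$ shows that $F_j$ acts on an element $x$ of weight $-\beta$ by $F_jx-v^{(\beta,\alpha_j^\vee)}xF_j$. So $F_j^{(n)}$ acts by $\sum_k\pm v^{a_k}F_j^{(n-k)}xF_j^{(k)}$ for some integers $a_k$, and this sum lies in $\bN$. Induction on $n$ gives the first claim.

The commutation formulas of~\cite[\S3.1]{lusztig} move $\bU^+$ past $\bN$ and past $\bU^-_J$ with coefficients in $R_J$. Freeness follows from the PBW basis for an order in which the roots of $L_J$ come last.
\end{proof}

Let $\Rep_J$ be the category of weight modules for $\bk\otimes\dot\bU_J^{\ge}$ that are unions of submodules finitely generated over $\bk$. Let $\sO_J(\bk)$ be the category of $\bk\otimes\dot\bU_J$-modules whose restriction lies in $\Rep_J$.

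For $\lambda\in\Lambda_J$, let $\Weyl_J(\lambda)\in\Rep_J$ be the Weyl module of the Levi subalgebra. Inducing it gives the \emph{parabolic Verma module} $M_J(\lambda)\in\sO_J(\bk)$. Let $\sD_J(\bk)$ be the thick subcategory of $\Db\sO_J(\bk)$ generated by these modules.

Over $K_J$ the module $M_J(\lambda)$ is simple. Indeed, by the quantum Casimir operator, a singular vector of weight $\lambda-\beta$ can exist only if $e^{(0,2\beta)}$ is a power of $v$. Then $\beta\in Q_J$, so the vector lies in the simple module $\Weyl_J(\lambda)$.

Kempf's vanishing theorem holds for all specializations of $v$~\cite{woodcock,rh}. We use its two usual consequences (cf.~\cite[II.4]{jantzen}). First, restriction $\Rep_J\to\Rep_\varnothing$ preserves all $\Ext$ groups between modules finitely generated over $\bk$. Second, $\Ext^n(\Weyl_J(\mu),X)=H^n(\bU^+,X)_\mu$ for $X\in\Rep_J$. Since induction is exact, we deduce that
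\begin{equation}\label{eq:kempf}
\Ext^n_{\sO_J}(M_J(\mu),X)\cong H^n(\bU^+,X)_\mu\cong\Ext^n_{\sO}(M(\mu),X).
\end{equation}

\begin{lem}\label{lem:amplitude}
Let $X\in\sO_J(\bk)$ be a finite extension of parabolic Verma modules, and let $\mu\in\Lambda_J$. If $\Ext^{>0}(M_J(\nu),X)=0$ for all $\nu\succ\mu$ in $\Lambda_J$, then $\Ext^{>1}(M_J(\mu),X)=0$.
\end{lem}

\begin{proof}
We work in $\Db\Rep_J$. Let $N(\nu)$ be coinduced from the dual Weyl module of the Levi subalgebra. Coinduction is exact by the PBW theorem. So $R\Hom(\Weyl_J(\nu'),N(\nu))=0$ for $\nu'\ne\nu$. Moreover, if the cohomology of a complex $C$ has no weight $\succ\nu$, then $R\Hom(\Weyl_J(\nu),C)=C_\nu$, and there is a morphism $C\to C_\nu\otimes N(\nu)$ which is the identity in weight $\nu$.

Start with $C=X$. While the cohomology of $C$ has a weight $\succ\mu$, choose a maximal such weight $\nu$, which lies in $\Lambda_J$, and replace $C$ by the cocone of this morphism. At each step $C_\nu=R\Hom(\Weyl_J(\nu),X)$ lies in degree $0$, so $C$ stays in degrees $0$ and $1$. The process terminates, and then $R\Hom(\Weyl_J(\mu),X)=C_\mu$.
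\end{proof}

\subsection{Statement}

\begin{thm}\label{thm:main}
For every $J\subset\sS$ and every commutative Noetherian $R_J$-algebra $\bk$ of finite global dimension, there is a $\bk$-linear equivalence
\[
\Phi_J:\Db_\IW(\Fl_J,\bk)\xrightarrow{\sim}\sD_J(\bk)
\]such that $\Phi_J(\cW^J_\lambda)\cong M_J(\lambda)$ for all $\lambda\in\Lambda_J$. These equivalences commute with extension of scalars, and they identify $\pi_J^\dagger$ with restriction from $\dot\bU_J$ to $\dot\bU_\varnothing$.
\end{thm}

Until \S\ref{ss:proof} we take $J=\varnothing$.

\subsection{Slices and factorization}

For $\mu\in\bX$, let $Y_\mu$ be the reduced ind-variety of elements $g=utu^-$ of $G(\C[z^{\pm1}])$ such that $u$, $z^{-\mu}t$, $u^-$ are rational maps to $U^+$, $T$, $U^-$ with value $1$ at $\infty$. These are the generalized slices of~\cite{bfn}. The \emph{divisor} $\sum_{x\in\C}\nu_x\cdot x$ of $g$ is that of $t$. For $x\neq0$ we have $-\nu_x\in Q$.

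Let $\mu$ be dominant. Then $Y_\mu$ is the opposite Schubert cell through $z^\mu$. Its product with $X_\mu$ is an open subset of $\Fl$, and loop rotation contracts it to $z^\mu$. Invertible functions on $Y_\mu$ are therefore constant, and there is a unique lift $\theta:Y_\mu\to\widehat G$ with $\theta(z^\mu)=\hat z^\mu$.

For any $\mu$ and dominant $\nu$ there is a \emph{shift map} $Y_\mu\to Y_{\mu+\nu}$, $g\mapsto gz^\nu n$, where $n\in U^-[z]$ is uniquely determined. Its fibers are the affine spaces in~\eqref{eq:Tnu}. By uniqueness, $\theta(gz^\nu n)=\theta(g)\hat z^\nu n$ when $\mu$ is dominant. We use this formula to define $\theta$ for all $\mu$.

For $\beta\in Q$, the \emph{zastava space} is $Z^\beta=Y_{-\beta}\cap U^+_\scO B^-_\scO$. A point $\zeta=utu^-$ of it has a divisor $-\sum_{w\ne0}\beta_w\cdot w$, and we put $\chi(\zeta)=\chi_0(u)$. Finally, let $S^\pm_\mu$ be the $U^\pm_\scK$-orbit of $z^\mu$ in $\Gr$. Let $\Sigma_\beta=S_0^+\cap S^-_{-\beta}$, with the function $\chi(n^{-1}G_\scO)=\operatorname{Res}\chi(n)\,dz$.

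The following is a form of the factorization property of~\cite{bfgm}.

\begin{lem}\label{lem:fact}
Let $g\in Y_\nu$ and $\zeta\in Z^\beta$ have disjoint divisors. There is a point $g\diamond\zeta=agb\in Y_{\nu-\beta}$, with $a\in U^+_\scO$ and $b\in B^-_\scO$, such that $\chi_0(a)=\chi(\zeta)$ and the $T$-component of $b$ is that of $\zeta$. The operation $\diamond$ is associative. It identifies the space of such pairs with the space of points of $Y_{\nu-\beta}$ equipped with such a splitting of their divisor.

The locus in $Z^\beta$ where the divisor is supported at one point is $\C^\times\times\Sigma_\beta$, compatibly with $\chi$.
\end{lem}

\begin{proof}
A rational function vanishing at $\infty$ is the sum of its polar parts. By induction along the central series, $u$ and $u^-$ are determined by their cosets modulo $U^\pm(\scO_x)$ for $x\in\C$, and these cosets can be prescribed freely. So a point of a slice amounts to the collection of its double cosets $U^+(\scO_x)gB^-(\scO_x)$.

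Define $g\diamond\zeta$ to have the double cosets of $\zeta$ on the divisor of $\zeta$, and those of $g$ elsewhere. This operation and its inverse are algebraic, because partial fraction decomposition for coprime monic denominators is algebraic. The functions $\chi(u)$ add, which gives the value of $\chi_0(a)$.

At $w\ne0$ the double coset amounts to the point $u^{-1}G(\scO_w)$ of a copy of $\Sigma_\beta$. Identify this copy with $\Sigma_\beta$ by $\xi(z)\mapsto\varsigma(-z)\xi(z-w)$. The residue theorem for $\chi(u)\,dz/z$ shows that the two functions $\chi$ agree.
\end{proof}

For $\lambda$ dominant, $\zeta\mapsto z^\lambda\diamond\zeta$ identifies $Z^\beta$ with the preimage of $X_\lambda$ in $Y_{\lambda-\beta}$. Taking $\lambda-\beta$ dominant, we see that $Z^\beta$ is smooth, affine and irreducible of dimension $2|\beta|$.

Call $\zeta$ \emph{generic} if its divisor is $-\sum_k\alpha_{i_k}^\vee\cdot w_k$ with the $w_k$ distinct. We call $i_k$ the color of $w_k$. Generic points have coordinates $w_k,y_k\in\C^\times$, defined by
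\[
\chi_i(u)=\sum_{i_k=i}\frac{y_k}{1-z/w_k}.
\]
In particular $\chi(\zeta)=\sum y_k$.

Define $h(g,\zeta)\in\Gm$ by $\theta(g\diamond\zeta)=h(g,\zeta)\,a\,\theta(g)\,b$. The next formula is a variant of the equation of the zastava boundary in~\cite{bdf}.

\begin{lem}\label{lem:h}
For a suitable choice of the lifts $\hat z^\lambda$, and for $\zeta$ generic,
\[
h(g,\zeta)=\prod_k(y_kw_k)^{d_{i_k}}\prod_{k<l}(w_k-w_l)^{(\alpha^\vee_{i_k},\alpha^\vee_{i_l})}\prod_{k,x}(x-w_k)^{-(\nu_x,\alpha^\vee_{i_k})}.
\]
\end{lem}

\begin{proof}
First let $g=z^\lambda$ and $\beta=\sum n_i\alpha_i^\vee$, with $\lambda$ and $\lambda-\beta$ dominant. For each $i$, take coprime polynomials $p_i,q_i$ with $q_i$ monic of degree $n_i>\deg p_i$. There is a unique matrix in $\mathrm{SL}_2(\C[z])$ with second column $(p_i,q_i)$ and lower left entry of degree $<n_i$. Let $g_i$ be its image under $\varphi_i$, and order $\sS$. The Gauss decomposition of $z^\lambda\prod_ig_i$ has
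\begin{equation}\label{eq:chart}
t=z^\lambda\prod_iq_i^{-\alpha_i^\vee},\qquad
u=\prod_ix_i\Bigl(z^{\langle\lambda,\alpha_i\rangle}\frac{p_i}{q_i}\prod_{j<i}q_j^{-\langle\alpha_j^\vee,\alpha_i\rangle}\Bigr).
\end{equation}
Multiplying by $U^+[z]$ on the left and by $U^-[z]$ on the right, we obtain a point $az^\lambda b\in Y_{\lambda-\beta}$, with $a\in U^+[z]$ and $b\in G[z]$.

The ratio of $\theta$ to $a\hat z^\lambda b$ is an invertible function of the $(p_i,q_i)$, and it extends $h$. So it is a constant times a monomial in the resultants of the pairs $(p_i,q_i)$. Under conjugation by $T$ it has weight $(\beta,-)=\sum n_id_i\alpha_i$, while the $i$-th resultant has weight $n_i\alpha_i$. The exponents are therefore the $d_i$. Now the $i$-th resultant is $\prod_{i_k=i}p_i(w_k)$, and~\eqref{eq:chart} gives
\[
-w_ky_k=w_k^{\langle\lambda,\alpha_i\rangle}\frac{p_i(w_k)}{q_i'(w_k)}\prod_{j<i}q_j(w_k)^{-\langle\alpha_j^\vee,\alpha_i\rangle}.
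\]
This proves the formula up to a constant.

Next let $\nu$ and $\nu-\beta$ be dominant. By associativity, the formula holds up to a constant for the points $g=z^\lambda\diamond\zeta'\in Y_\nu$ with $\zeta'$ generic. These points are dense in $Y_\nu\cap\overline{X_\lambda}$, so it holds up to a constant on $Y_\nu$.

The shift map for a dominant $\nu'$ multiplies both sides by $\prod_kw_k^{-(\nu',\alpha_{i_k}^\vee)}$. Hence the formula holds for all $\nu$, up to a constant depending only on $\beta$. This constant is multiplicative in $\beta$, and we remove it by rescaling the $\hat z^\lambda$ by a character.
\end{proof}

Put $h_0=h(z^\varsigma,-)$. By density, for all $\zeta$ the image of $(h,b)$ in $\widehat T$ is
\begin{equation}\label{eq:ratio}
h_0(\zeta)\cdot\prod_ww^{-((\nu-\varsigma,\beta_w),\,\beta_w)}\cdot\prod_{x,w}(1-x/w)^{-(\nu_x,\beta_w)},
\end{equation}
where the first and last factors lie in $\Gm$.

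\subsection{Weight functors}

For a subset $C\subset\C$, let $Y_\mu(C)$ and $Z^\beta(C)$ be the loci where the divisor is supported in $C$. Fix $i_0\in\sS$. Pull $\cF$ back to $\C\times Y_\mu$ along $(s,g)\mapsto x_{i_0}(-s)\theta(g)$, and set
\begin{align*}
H_\mu(C,\cF)&=R\Gamma_c\bigl(\{\re s\ge0\}\times Y_\mu(C),\cF\bigr)\bigl[1-\langle\mu,2\rho\rangle-\dim U^+\bigr]&&(0\in C),\\
\Omega^\beta(C)&=R\Gamma_c\bigl(Z^\beta(C)\cap\{\re\chi\ge0\},h_0^*\cL\bigr)\bigl[2|\beta|\bigr]&&(0\notin C).
\end{align*}
The second complex is defined over $\cA$. The first vanishes on complexes that are locally constant in $s$, so it is a functor on $\Db_\IW(\Fl,\bk)$.

By~\eqref{eq:Tnu} we have $H_{\mu+\nu}(C,\sT_\nu\cF)=H_\mu(C,\cF)$. Shift maps commute with $\diamond$, so all constructions below respect this identification. They also commute with extension of scalars.

For $\mu$ dominant, loop rotation contracts $\C\times Y_\mu$ to $\C\times\{z^\mu\}$. Thus $H_\mu(\C,\cF)$ computes the vanishing cycles of the $!$-restriction of $\cF$ to $X_\mu$. Shifting, we obtain for all $\mu$
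\begin{equation}\label{eq:rep}
H_\mu(\C,\cF)\cong R\Hom(\cW_\mu,\cF).
\end{equation}

Put $\Pi_c=\{\re w\ge-c\}$, and let $\mathsf b$ be the band $\{-2\le\re w\le-1\}$. We define
\[
V_\mu(\cF)=H_\mu([0,\infty),\cF),\qquad A^\beta=\Omega^\beta((0,\infty)),\qquad B^\beta=\Omega^\beta(\mathsf b).
\]

\begin{lem}\label{lem:flow}
The following natural maps are isomorphisms:
\begin{enumerate}
\item $H_\mu(\Pi_c,\cF)\to V_\mu(\cF)$, for $c\ge0$;
\item $H_\mu([0,1),\cF)\to V_\mu(\cF)$, $H_\mu(\{\re w>-1\},\cF)\to H_\mu(\C,\cF)$, and $\Omega^\beta((1,\infty))\to A^\beta$;
\item the restriction map to $\Omega^\beta(\Pi_0\smallsetminus0)$ from the analogous complex for the locus $\re\psi\ge0$, where $\psi(\zeta)=\sum_w|\beta_w|w$.
\end{enumerate}
Moreover $B^\beta\cong A^\beta$.
\end{lem}

\begin{proof}
Push forward, with compact supports, to the space of divisors. Consider a path along which the nonzero points move without meeting each other or $0$. By Lemma~\ref{lem:fact}, the fibers over this path form a trivial family, in which each point of $\Fl$ moves within its $I_0$-orbit and $\chi$ is constant. So the pushforward is constant along the path. Its compactly supported cohomology therefore vanishes on any set fibered by half-open paths of this kind.

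In (2), and for the pair $\Pi_0\subset\Pi_c$, dilation fibers the complement in this way. For the pair $[0,\infty)\subset\Pi_0$, stratify by the multiplicity at $0$, and multiply the arguments of all points by a common factor. In (3), stratify by the degree of the part of the divisor lying in $\re w<0$, and translate this part horizontally.

Finally, scaling the distance to one edge of $\mathsf b$ replaces the band by a line. This line is isotopic to $(0,\infty)$ through embedded arcs in $\C^\times$.
\end{proof}

The same vanishing gives a Thom--Sebastiani principle. Suppose that $\mathbb R_{>0}^2$ acts on a space, scaling two real functions $\phi_1,\phi_2$ independently, and that a complex is locally constant along the orbits. Then restriction from $\{\phi_1+\phi_2\ge0\}$ to $\{\phi_1\ge0,\ \phi_2\ge0\}$ is an isomorphism on $R\Gamma_c$.

Let $C$ be star-shaped about $0$, and let $C'$ be a band in $\re w<0$ or a positive ray, disjoint from $C$. Use principal logarithms of $1-x/w$, and of $-w$ on a band or of $w$ on a ray. These trivialize the pullback of $\cL$ along the last two factors of~\eqref{eq:ratio}. Now pull $\cF$ back along
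\[
(s,g,\zeta)\mapsto(s+\chi(\zeta),\,g\diamond\zeta).
\]
By $I_0$-equivariance the result is $\cF\boxtimes h_0^*\cL$. Conjugation by $\varsigma(\mathbb R_{>0})$ on the two factors scales $s$ and $\chi$. So the Thom--Sebastiani principle shows that the divisors in $C\cup C'$ having degree $-\beta$ in $C'$ contribute
\begin{equation}\label{eq:kunneth}
H_{\mu+\beta}(C,\cF)\otimes^L_\cA\Omega^\beta(C')
\end{equation}
to $H_\mu$.

Extension by zero from $[0,1)\cup(1,\infty)$, and restriction from $\Pi_2$ to $\Pi_{1/2}\cup\mathsf b$, now give natural transformations
\[
\mathsf a:V_{\mu+\beta}\otimes A^\beta\to V_\mu,\qquad\delta_\beta:V_\mu\to V_{\mu+\beta}\otimes B^\beta.
\]
The same computation, applied to the points $z^\lambda\diamond\zeta$, gives
\begin{equation}\label{eq:VW}
V_{\lambda-\beta}(\cW_\lambda)=\bk\eta\otimes A^\beta,
\end{equation}
where $\eta$ corresponds to the identity of $\cW_\lambda$. If $\mu\not\preceq\lambda$, all the complexes $H_\mu(C,\cW_\lambda)$ vanish.

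Stratify $Y_\mu(\Pi_2)$ by the degree in $\mathsf b$. By~\eqref{eq:rep}, \eqref{eq:kunneth} and Lemma~\ref{lem:flow}, we obtain a finite functorial filtration of $V_\mu(\cF)$, ordered by increasing $\beta$, with
\begin{equation}\label{eq:filt}
\operatorname{gr}_\beta V_\mu(\cF)=R\Hom(\cW_{\mu+\beta},\cF)\otimes B^\beta.
\end{equation}
The map $\delta_\beta$ kills the steps that precede $\beta$. On $\operatorname{gr}_\beta$ it is induced by the natural map $R\Hom(\cW_{\mu+\beta},\cF)\to V_{\mu+\beta}(\cF)$.

\begin{lem}\label{lem:conc}
The complexes $A^\beta$ and $B^\beta$ are projective $\cA$-modules in degree $0$, of the same rank as $\bU^+_\beta$.
\end{lem}

\begin{proof}
These complexes are perfect, so it suffices to treat $A^\beta$ over a field.

By Lemma~\ref{lem:flow} and the Thom--Sebastiani principle, $A^\beta$ is computed on the locus $\re(\chi+\psi)\ge0$. The function $\chi+\psi$ is homogeneous for the combination of $\varsigma$ and loop rotation. So $A^\beta$ is the complex of vanishing cycles of $(\chi+\psi)_!\,h_0^*\cL[2|\beta|]$. Since $Z^\beta$ is smooth and affine, this lies in degrees $\ge0$.

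For the opposite bound we use two facts from~\cite[\S3]{mv}: $\dim(S^+_\nu\cap S^-_{\nu-\beta})\le|\beta|$, and the boundary of $S^+_0$ is a hyperplane section of its closure. We claim that, for $\beta\ne0$, the function $\chi$ is nonconstant on every component $\Sigma$ of $\Sigma_\beta$ of dimension $|\beta|$ (cf.~\cite{fgv}).

Suppose not. As $\Sigma$ is stable under $T_\scO$, all the $\chi_i(n)$ are then regular on $\Sigma$. The variety $\overline\Sigma\cap S^-_{-\beta}$ contains $z^{-\beta}$, so it meets the boundary of $S_0^+$ in dimension $|\beta|-1$. Hence it meets some $S^+_{-\alpha_i^\vee}$. But the retraction from $\bigcup_nS^+_{n\alpha_i^\vee}$ to the Grassmannian of $L_{\{i\}}$ sends $\Sigma$ to the base point, and sends $S^+_{-\alpha_i^\vee}$ away from it. This contradiction proves the claim.

The set $\Sigma_\beta\cap\{\re\chi\ge0\}$ is the union of $\chi^{-1}(0)$ and the product of $\chi^{-1}(1)$ with a closed half-plane minus a boundary point. So its compactly supported cohomology, with coefficients in any local system, lies in degrees $\le2|\beta|-1$. The divisors with $k$ distinct points on $(0,\infty)$ and given multiplicities form a $k$-cell. By Lemma~\ref{lem:fact}, $A^\beta$ therefore lies in degrees $\le0$.

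The same cells compute its rank. Let $\omega_\beta$ be the compactly supported Euler characteristic of $\Sigma_\beta\cap\{\re\chi\ge0\}$, and let $\omega=\sum\omega_\beta e^{-\beta}$. Then
\[
\sum_\beta\operatorname{rk}(A^\beta)e^{-\beta}=\sum_k(1-\omega)^k=\omega^{-1}.
\]
After translation by $z^\varsigma$, the function $\chi$ is invariant under loop rotation. Passing to fixed points, we find that $\omega_\beta=0$ unless $\varsigma-\beta=w\varsigma$ for some $w\in\Wf$. In that case $\omega_\beta$ is the Euler characteristic of the intersection of $\{u\in U^+:\re\chi(u)\ge0\}$ with the cell $U^-wB^-/B^-$.

This set meets each fiber of the projection to a minimal partial flag variety in a closed half-plane or not at all. So the Euler characteristic changes sign under $w\mapsto ws_i$, and equals $(-1)^{\ell(w)}$. By the Weyl denominator formula, $\omega=\prod_{\alpha>0}(1-e^{-\alpha^\vee})$.
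\end{proof}

If all the complexes $R\Hom(\cW_\nu,\cF)$ lie in degrees $\ge0$, then~\eqref{eq:filt} shows that the same holds for $V_\mu(\cF)$, and that
\begin{equation}\label{eq:hom}
\Hom(\cW_\mu,\cF)=\bigcap_{\beta\ne0}\ker\bigl(\delta_\beta|_{H^0V_\mu(\cF)}\bigr).
\end{equation}
This applies to perverse sheaves. By shifting, it also applies to finite extensions of Wakimoto objects.

\subsection{The action of the quantum group}

Let $\bm=(i_1^{(n_1)},\dots,i_r^{(n_r)})$ index a monomial $E_\bm$ in divided powers, of weight $\beta$. Choose $1\le p_1<\dots<p_r\le2$. Let $\sigma_\bm\subset Z^\beta$ be the set of generic points with all $y_k>0$ that have, for each $a$, exactly $n_a$ points of color $i_a$ on the line $\re w=-p_a$. Orient it by $\prod_k d(\operatorname{Im}w_k)\wedge dy_k$.

This manifold is closed in $Z^\beta$. Indeed, along a convergent sequence the $y_k$ are bounded, because their sum is $\chi$. So the limit of $\chi_i(u)$ has only simple poles. But a point with $\beta_w=n\alpha_i^\vee$ is a pole of $\chi_i(u)$ of order exactly $n$.

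We give $\sigma_\bm$ the following determination. Use the real logarithm of $y_k$. Use the principal logarithm of $w_k-w_l$ when $w_k$ lies to the right of $w_l$. For two points on the same line, use the mean of the principal logarithms of $\pm(w_k-w_l)$. Integration then gives a map $\sigma_\bm:B^\beta\to\cA$, and hence a natural transformation
\[
e_\bm=(1\otimes\sigma_\bm)\circ\delta_\beta:V_\mu\to V_{\mu+\beta}.
\]

For $r>0$ let $\Gamma_r=\{r-\tau^2+\sqrt{-1}\,\tau:\tau\in\mathbb R\}$. Given a sequence $\bj$ and $0<r_1<\dots<r_n$, consider the generic points for which $w_k\in\Gamma_{r_k}$ has color $j_k$, and $y_k\in\Gamma_1$. Use the principal logarithms of $y_k$, $w_k$, and $w_l-w_k$ for $k<l$. This closed submanifold has compact intersection with $Z^\beta(\Pi_2)\cap\{\re\chi\ge0\}$. Once oriented, it defines by Poincar\'e duality a class in $V_{\lambda-\beta}(\cW_\lambda)$. Restriction to the ray shows that this class is $\eta\otimes c_\bj$, with $c_\bj\in A^\beta$ independent of $\lambda$ and of the $r_k$.

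\begin{prop}\label{prop:generic}
The assignment $c_\bj\mapsto f_\bj$ identifies $A=\bigoplus A^\beta$ with a subalgebra of $\bN$ of full rank. Over $K$, it identifies $V(\cW_\lambda)=\bigoplus_\mu V_\mu(\cW_\lambda)$ with $M(\lambda)$, so that $\mathsf a$ is the action of $A$ and $e_\bm$ is the action of $E_\bm$. The functionals $\sigma_\bm$ embed $B^\beta$ in $\bN_\beta=(\bU^+_\beta)^*$, with image containing $A^\beta$.
\end{prop}

\begin{proof}
We may assume that $\lambda$ is dominant. We first compute $e_\bi(\eta\otimes c_\bj)$, which is an intersection number. The intersection points are indexed by a permutation $\tau$ as in~\eqref{eq:shap} and signs $\epsilon_k$. They are given by $y_k=1$ and
\[
w_k=-p_{\tau(k)}+\epsilon_k\sqrt{-1}\,\sqrt{r_k+p_{\tau(k)}}.
\]
The two chosen arguments of $w_l$ differ by $\pi\epsilon_l$. For $k<l$, the two arguments of $w_l-w_k$ agree if $\tau(k)>\tau(l)$. If $\tau(k)<\tau(l)$ they differ by $\pi\epsilon_l$, because then $|\operatorname{Im}w_l|>|\operatorname{Im}w_k|$. By Lemma~\ref{lem:h}, the two determinations differ by the factor $\prod_l\kappa_l^{-\epsilon_l}$.

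Both cycles are products of real surfaces, so $\tau$ contributes no sign. Changing $\epsilon_l$ reverses the sign of the intersection. With a suitable orientation of $\Gamma_r\times\Gamma_1$, the total is therefore the right-hand side of~\eqref{eq:shap}.

The matrix~\eqref{eq:shap} has rank $\operatorname{rk}\bU^+_\beta$. By Lemma~\ref{lem:conc}, it follows that over $K$ the $c_\bj$ span, the $e_\bi$ separate points, and the $c_\bj$ satisfy exactly the same linear relations as the $f_\bj$. By construction $\mathsf a(c_\bj\otimes c_{\bj'})=c_{\bj\bj'}$. So $\mathsf a$ is multiplication, and $A$ is a subalgebra.

Slide the lines of $\sigma_\bi$ into $\Pi_{1/2}$. Fubini's theorem then gives $e_\bi e_\bm=e_{\bi\bm}$ as maps to $V_\lambda(\cW_\lambda)$.

Next, move $n$ consecutive lines together, each carrying one point of color $i$. Remove the collision locus at the end of this homotopy. The homotopy is then proper, by the argument showing that $\sigma_\bm$ is closed. Its end consists of one copy of the cycle for $i^{(n)}$ for each permutation $\tau$ of $n$ letters, with coefficient $v_i^{\binom n2-2\ell(\tau)}$. These coefficients add up to the quantum factorial $[n]_i!$. Hence $e_\bi e_\bm=E_\bi E_\bm$ for all $\bi$, and so $e_\bm=E_\bm$.

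Finally, consider $\delta_\beta:R\otimes A^\beta\to R\otimes B^\beta$ on $V_{\lambda-\beta}(\cW_\lambda)$. Up to a power of $v$, its coefficient of $e^{(0,\beta)}$ is a map $\delta':A^\beta\to B^\beta$ with $\sigma_\bm\delta'(x)=\langle E_\bm,x\rangle$. This map is injective, hence generically bijective. The remaining claims follow.
\end{proof}

\begin{prop}\label{prop:integral}
We have $A^\beta=B^\beta=\bN_\beta$ for all $\beta$.
\end{prop}

\begin{proof}
This holds for $\beta=n\alpha_i^\vee$, since $f_i^n\in A$. Suppose that $\gamma$ is minimal with $A^\gamma\ne\bN_\gamma$. Then there is a finite residue field $\bk$ of $\cA$ and a nonzero $x\in\bk\otimes A^\gamma$ whose image in $\bk\otimes\bN$ is zero.

Choose $l>0$ with $v^l=1$ in $\bk$. Choose $\lambda=\sum n_i\alpha_i^\vee\in lQ$ such that $\lambda$ and $\mu=\lambda-\gamma$ are dominant. Specialize $R\to\cA\to\bk$ by $e^{(0,\kappa)}\mapsto v^{(\varsigma-\lambda,\kappa)}$. Then $K_i(\lambda)=1$ in $\cA$, and $K_i(\nu)=1$ in $\bk$ for all $\nu\in lQ$.

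View $x$ in $V_\mu(\Delta_\lambda)$. We check that all the maps $\delta_\beta$ with $\beta\ne0$ kill it. The expression~\eqref{eq:shap} vanishes over $\cA$, because $\kappa_1=1$. So $\delta_\gamma$ is zero on $V_\mu(\Delta_\lambda)$ over $\cA$, and hence over $\bk$. For $0\prec\beta\prec\gamma$, minimality gives $A^{\gamma-\beta}=\bN_{\gamma-\beta}$, so $e_\bm x=0$ for all $\bm$ of weight $\beta$. Minimality also gives $B^\beta=\bN_\beta$, so $\delta_\beta x=0$. By~\eqref{eq:hom}, $x$ defines a nonzero morphism $\phi:\Delta_\mu\to\Delta_\lambda$.

On a highest weight vector with $K_i=1$, each $E_i^{(k)}f_i^l\eta$ with $k>0$ is divisible by $v_i^l-v_i^{-l}$. So, again by~\eqref{eq:hom}, $f_i^l$ defines a morphism $\cW_{\nu-l\alpha_i^\vee}\to\cW_\nu$ for each $\nu\in lQ$. A composition of such morphisms gives $\phi':\Delta_0\to\Delta_\lambda$, corresponding to $\prod_if_i^{n_i}$. This element is nonzero in $\bk\otimes\bN$.

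The object $\Delta_0$ is simple, so the image of $\phi'$ is the socle of $\Delta_\lambda$. By Lemma~\ref{lem:socle}, $\phi'$ factors through $\phi$. Since $\mathsf a$ is natural, $\prod_if_i^{n_i}=x'x$ for some $x'\in\bk\otimes A$. This product vanishes in $\bk\otimes\bN$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof}

Let $\cE_J\subset\Db_\IW(\Fl_J,R_J)$ be the category of finite extensions of Wakimoto objects. A suitable $\sT_\nu$ makes any finite set of its objects perverse, over every residue field. So the $\Hom$ complexes between these objects are perfect, with Tor-amplitude in degrees $\ge0$, and $\cE_J$ is an exact category. By~\eqref{eq:adj} and~\eqref{eq:rep}, $R\Hom(\cW^J_\mu,\cW^J_\lambda)$ vanishes unless $\mu\preceq\lambda$, and it is $R_J$ if $\mu=\lambda$.

Call $\cT\in\cE_J$ \emph{$\mu$-acyclic} if $\Ext^{>0}(\cW^J_\nu,\cT)=0$ for all $\nu\succeq\mu$.

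\begin{lem}\label{lem:formal}
Let $\Phi:\cE_J\to\sO_J(R_J)$ be an exact $R_J$-linear functor with $\Phi\cW^J_\lambda\cong M_J(\lambda)$. Assume the following, for all $\mu\in\Lambda_J$ and $\cF\in\cE_J$.
\begin{enumerate}
\item $\Phi$ is bijective on $\Hom(\cW^J_\mu,\cF)$.
\item If $\Ext^{>0}(\cW^J_\nu,\cF)=0$ for all $\nu\succ\mu$, then $\Ext^{>1}(\cW^J_\mu,\cF)=0$.
\item If $\cF$ is $\mu$-acyclic, then $\Ext^{>0}(M_J(\mu),\Phi\cF)=0$.
\end{enumerate}
Then $\Phi$ induces an equivalence $\Db_\IW(\Fl_J,\bk)\cong\sD_J(\bk)$ for every $\bk$.
\end{lem}

\begin{proof}
Given $\cF$, only finitely many weights $\nu\succeq\mu$ lie below a weight occurring in $\cF$. Run through them in decreasing order, each time extending by copies of $\cW_\nu^J$ so as to kill $\Ext^1(\cW^J_\nu,-)$. By (2), this embeds $\cF$ in a $\mu$-acyclic object, with quotient in $\cE_J$.

Now compare the $\delta$-functors $\Ext^\bullet(\cW^J_\mu,-)$ on $\cE_J$, computed in $\Db(\cE_J)$, in $\Db_\IW$, and in $\sO_J$ after applying $\Phi$. All three are effaceable, the last one by (3). They agree in degree $0$ by (1), so they agree in all degrees. Hence the two realization functors out of $\Db(\cE_J)$ are fully faithful.

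Their images generate, by Lemma~\ref{lem:gen} and the definition of $\sD_J$. Both targets are idempotent complete, being thick in categories with bounded t-structures. This gives the equivalence over $R_J$. By~\eqref{eq:adj}, \eqref{eq:rep} and~\eqref{eq:kempf}, the $\Hom$ complexes between generators commute with extension of scalars on both sides. The equivalence over $\bk$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $J=\varnothing$]
By Proposition~\ref{prop:generic}, the map $\delta_\beta$ on $V_{\lambda-\beta}(\cW_\lambda)$ is bijective over $K$. Induction on $\beta$ in~\eqref{eq:filt} then shows that distinct Wakimoto objects are orthogonal over $K$. So each $\cF\in\cE$ becomes a direct sum of Wakimoto objects over $K$.

Consequently the operators $e_\bm$ and $\mathsf a$ satisfy the relations of the quantum group on $K\otimes V(\cF)$. They preserve the projective $R$-module $V(\cF)$. By Proposition~\ref{prop:integral}, we obtain an exact functor $V:\cE\to\sO(R)$ with $V(\cW_\lambda)=M(\lambda)$.

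We check the hypotheses of Lemma~\ref{lem:formal}. Since $B^\beta=(\bU^+_\beta)^*$, condition (1) is~\eqref{eq:hom}. Under the assumption of (2), both $V_\mu(\cF)$ and its pieces~\eqref{eq:filt} with $\beta\ne0$ lie in degree $0$. So the remaining piece lies in degrees $0$ and $1$.

If $\cF$ is $\mu$-acyclic, all the pieces~\eqref{eq:filt} of $V_\nu(\cF)$, for $\nu\succeq\mu$, are projective modules. Choose retractions $V_\nu(\cF)\to\Hom(\cW_\nu,\cF)$. They induce a $\bU^+$-linear map from the part of $V(\cF)$ in weights $\succeq\mu$ to the corresponding part of
\[
\bigoplus_{\nu\succeq\mu}\Hom(\cW_\nu,\cF)\otimes(\bU^+)^*.
\]
By~\eqref{eq:filt} this map is triangular, with isomorphisms on the diagonal. So $V(\cF)$ is cofree in these weights, and $H^{>0}(\bU^+,V(\cF))_\mu=0$. This proves (3).
\end{proof}

We record two properties of $\Phi=\Phi_\varnothing$:
\begin{equation}\label{eq:tor}
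\Phi(\cF)_\mu\cong V_\mu(\cF),\qquad\bigl(\cA\otimes^L_\bN\Phi(\cF)\bigr)_\mu\cong H_\mu(\{0\},\cF).
\end{equation}
It suffices to check these on $\cE$, where the first is the definition. For the second, the restriction map $V_\mu\to H_\mu(\{0\},-)$ kills the image of $\mathsf a$ for $\beta\ne0$. The induced map on coinvariants is an isomorphism for each $\cW_\lambda$. The second complex in~\eqref{eq:tor} is also the multiplicity of $\cW_\mu$ in the filtration of $\cF$ by Wakimoto objects.

\begin{prop}\label{prop:parabolic}
Over $R_J$ we have $\Phi(\pi_J^\dagger\cW_\lambda^J)\cong M_J(\lambda)$ for all $\lambda\in\Lambda_J$.
\end{prop}

\begin{proof}
By shifting, we may assume that $\lambda$ is dominant. Put $\cF=\pi_J^\dagger\Delta_\lambda^J$ and $X=\Phi(\cF)$.

\emph{Step 1: $X$ is a projective $R_J$-module in degree $0$, generated over $\bN$ by its weights in $\lambda-Q_J$.}
Consider the points $g=uz^\nu u^-$ of $Y_\nu(\{0\})$ that lie in $U^+_\scO z^\lambda P_J$. Comparing $L_J$-components shows that there are none unless $\nu\in\lambda-Q_J$. The map $g\mapsto z^\nu u^-G_\scO$ embeds this locus in $S^+_\lambda\cap S^-_\nu$, so its dimension is at most $|\lambda-\nu|$. Hence $H_\nu(\{0\},\cF)$ lies in degrees $\le0$.

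By~\eqref{eq:tor} and the graded Nakayama lemma, $X$ lies in degrees $\le0$ and is generated as claimed. It also lies in degrees $\ge0$ over every residue field, since $\cF$ is perverse. We note in addition that $X$ belongs to the thick subcategory generated by the $M(\nu)$ with $\nu\in\lambda-Q_J$.

\emph{Step 2: the case $J=\{j\}$.}
Put $m=\langle\lambda,\alpha_j\rangle$ and $\nu=\lambda-n\alpha_j^\vee$, with $n\ge1$. The locus of Step 1 is parametrized by~\eqref{eq:chart}, with
\[
q_j=z^n,\qquad p_j=b_0+\dots+b_{n-1}z^{n-1},\qquad b_0\ne0.
\]
On it, the function $\chi_0$ equals $-b_{n-m}$ if $n\ge m$, and is zero if $n<m$. By the weight argument of Lemma~\ref{lem:h}, the local system has monodromy $v_j^{2n}$ around $b_0=0$. Therefore
\[
H_\nu(\{0\},\cF)\cong
\begin{cases}R_J/(v_j^{2n}-1)&\text{if }n<m,\\ R_J[1]&\text{if }n=m,\\0&\text{if }n>m.\end{cases}
\]
By~\eqref{eq:tor}, this complex is the cone of $f_j:X_{\nu+\alpha_j^\vee}\to X_\nu$. So $X_\nu$ is free on $F_j^{(n)}\eta$ for $n<m$, and is zero for $n\ge m$.

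By Step 1 and Lemma~\ref{lem:alg}, $X$ is stable under the $F_j^{(n)}$, and is a quotient of $M_J(\lambda)$. The latter is torsion-free and generically simple, so $X\cong M_J(\lambda)$.

\emph{Step 3: for any $J$, the module $X$ belongs to $\sO_J(R_J)$.}
Let $j\in J$. Then $\cF$ is pulled back from $\Fl_{\{j\}}$. Consider an $\alpha_j^\vee$-string of weight spaces of $X$, as a module over the $E_j^{(n)}$. By Lemma~\ref{lem:gen} and Step 2, it lies in the thick subcategory generated by Weyl modules for quantum $\mathfrak{sl}_2$.

By Kempf vanishing in rank one, the string is finite, and extends uniquely to a module for Lusztig's form of quantum $\mathfrak{sl}_2$. By uniqueness over $K_J$, the operator $F_j$ of this extension is $f_j/(v_j-v_j^{-1})$. So $X$ is stable under all the $F_j^{(n)}$. Its weights are bounded above and invariant under the Weyl group of $L_J$, so it is locally finite.

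\emph{Step 4: conclusion.}
We now have a map $M_J(\lambda)\to X$, which is injective by generic simplicity. Let $C$ be its cokernel, and let $C'\subset C$ be the part with weights in $\lambda-Q_J$.

There are finitely many $\mu\ne\lambda$ in $\Lambda_J\cap(\lambda-Q_J)$. They are dominant, and by induction we may assume the proposition for them. Since $X_\lambda^J$ does not meet $\overline{X_\mu^J}$, we have $R\Hom_\sO(X,M_J(\mu))=0$ for these $\mu$.

The module $C'$ lies in the thick subcategory generated by the corresponding modules $\Weyl_J(\mu)$. So $R\Hom_\sO(X,-)$ kills the module induced from $C'$. The map from this induced module to $C$ has kernel and cokernel with no weight $\succeq\nu$, for any $\nu\in\lambda-Q_J$. By Step 1 and~\eqref{eq:kempf}, they are killed by $R\Hom_\sO(X,-)$ as well. Hence the surjection $X\to C$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in general]
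By Proposition~\ref{prop:parabolic} and the argument of its Step 3, $\Phi\circ\pi_J^\dagger$ defines an exact functor $\cE_J\to\sO_J(R_J)$ sending $\cW_\lambda^J$ to $M_J(\lambda)$. Morphisms commute with the $F_j^{(n)}$ because the modules are torsion-free. By~\eqref{eq:adj}, the case $J=\varnothing$, and~\eqref{eq:kempf}, we have
\[
\Ext^n(\cW^J_\mu,\cF)\cong\Ext^n_\sO\bigl(M(\mu),\Phi\pi_J^\dagger\cF\bigr)\cong\Ext^n_{\sO_J}\bigl(M_J(\mu),\Phi\pi_J^\dagger\cF\bigr).
\]
For $n=0$ this isomorphism is the map induced by the functor. This gives conditions (1) and (3) of Lemma~\ref{lem:formal}. Condition (2) follows from Lemma~\ref{lem:amplitude}. The stated compatibilities hold by construction.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The affine Grassmannian}

\begin{cor}
Let $\bk$ be a commutative Noetherian ring of finite global dimension, and let $v\in\bk^\times$. The category of $v^2$-twisted Iwahori--Whittaker perverse sheaves on $\Gr$ is equivalent to the category of weight modules for Lusztig's quantum group of $G^\vee$ that are finitely generated over $\bk$. The equivalence sends $\Delta^\sS_{\lambda+\varsigma}$ to the Weyl module of highest weight $\lambda$.
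\end{cor}

\begin{proof}
For $J=\sS$ we have $\bN\subset\bU_\sS^-$, so $\dot\bU_\sS$ is Lusztig's modified integral form. The Wakimoto objects are the standard objects, and the $M_\sS(\lambda)$ are the Weyl modules. On each side, the nonpositive part of the t-structure is generated by these objects under extensions, direct summands and the shift $[1]$. So $\Phi_\sS$ is t-exact.
\end{proof}

For $v=1$ this is~\eqref{eq:intro}.

\subsection{Consequences for quantum groups}

\begin{cor}
Let $\bk$ be a field, with arbitrary twisting parameters.
\begin{enumerate}
\item The category $\sD_J(\bk)$ is the bounded derived category of a highest weight category whose objects have finite length.
\item Up to equivalence, $\sD_\varnothing(\bk)$ depends only on the $W$-orbit of the homomorphism $R\to\bk$.
\item We have $\dim\Hom(M(\mu),M(\lambda))\le1$ for all $\lambda$ and $\mu$.
\end{enumerate}
\end{cor}

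\begin{proof}
For (1), transport the perverse t-structure. The standard and costandard objects are perverse, so the usual argument of~\cite[\S3.3]{bgs} applies. For (2), transport the equivalences $\sT_y$. For (3), shift so that $\lambda$ and $\mu$ are dominant. By Lemma~\ref{lem:socle}, a morphism $\Delta_\mu\to\Delta_\lambda$ is determined by its restriction to the socles, which are simple with endomorphism ring $\bk$.
\end{proof}

\end{document}
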